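\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bp}{\mathbb P}
\newcommand{\cg}{\mathcal G}
\newcommand{\cc}{\mathcal C}
\newcommand{\ch}{\mathcal H}
\newcommand{\red}{\mathcal R}
\newcommand{\eK}{\mathbf K}
\newcommand{\eE}{\mathbf E}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Light-load laws for rough elastic contact]
{Exact Light-Load Laws for Elastic Contact with a Gaussian Rough Surface}
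\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An elastic half-space pressed against a rough rigid surface touches it on a small fraction $A$ of the nominal area. Two theories predict that $A\sim\kappa\bar p/(E^*\sigma)$ as the load $\bar p$ tends to zero, where $E^*$ is the contact modulus and $\sigma$ the root mean square slope. The asperity model of Bush, Gibson and Thomas neglects the elastic interaction between contacts and gives $\kappa=\sqrt{2\pi}$. Persson's theory gives $\kappa=\sqrt{8/\pi}$. We determine the limit for the full elastic problem. For every smooth stationary Gaussian surface with nondegenerate slope and covariance $o(1/\log|x|)$ at infinity, $\kappa=\sqrt{8\eK\eE/\pi}$, where the complete elliptic integrals $\eK,\eE$ depend only on the anisotropy of the slope. For isotropic surfaces this equals $\sqrt{2\pi}$. The contact pressure converges to a Rayleigh law. We also find the asymptotic relation between load and mean gap, both for smooth surfaces and for fractal surfaces without a short-wavelength cutoff. It is Gaussian rather than exponential, and the stiffness is of order $\bar p\sqrt{\log(1/\bar p)}$. For this relation the condition on the covariance cannot be weakened to $O(1/\log|x|)$.
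\end{abstract}

\maketitle

\section{Introduction}
Frictionless contact between an elastic half-space and a rigid surface of height $h$ is a one-sided constraint problem. Given a nominal pressure $\bar p>0$, one seeks the position $u$ of the elastic surface and the contact pressure $p$ such that
\begin{equation}\label{eq:intro}
u\geq h,\qquad p=\bar p+\tfrac{E^*}{2}(-\Delta)^{1/2}u\geq0,\qquad p=0\ \text{ on }\{u>h\}.
\end{equation}
The standard model of roughness takes $h$ to be a stationary Gaussian field on $\R^2$. The quantities of interest are the area fraction $A$ of $\{u=h\}$ and the mean gap $z=\E(u-h)$. Since Archard \cite{Archard}, proportionality between $A$ and $\bar p$ has been the usual explanation of Amontons' law of friction. The coefficient is written $\kappa=E^*\sigma A/\bar p$, with $\sigma^2=\E|\nabla h|^2$.

There are two classical predictions. Asperity models, introduced by Greenwood and Williamson \cite{GW}, treat each summit of $h$ as a separate Hertz contact. The version of Bush, Gibson and Thomas \cite{BGT} gives $\kappa\to\sqrt{2\pi}$ as $\bar p\to0$ for isotropic surfaces, with a load that decays like a Gaussian tail in $z$. Persson's theory \cite{Persson01} lets the pressure diffuse as shorter wavelengths are added to $h$. It gives $\kappa\to\sqrt{8/\pi}$ and a load that decays exponentially in $z$, so that the stiffness is proportional to the load \cite{Persson07}.

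Neither prediction is derived from \eqref{eq:intro}. Pressure acts on $u$ through the kernel $1/|x|$, which is not integrable, so every contact lifts the surface at all the others. Asperity models omit this effect. Persson's diffusion equation is exact at full contact, but its use at partial contact is an assumption \cite{DPM}. Simulations typically give values between the two constants \cite{Hyun,PDM}. These values drift with the load and depend on the spectrum \cite{YAM15,YAM17,ZM}, and at very light loads finite-size effects take over \cite{Pastewka}. To our knowledge the limit of $\kappa$ for \eqref{eq:intro} has not been established, nor even its existence. This is the problem we solve.

The method is to compare the surface with a copy of itself in which one high summit has been planted. The solution $u$ is the smallest function satisfying the two inequalities in \eqref{eq:intro}, and it is a convex function of $h$. The Gaussian Poincar\'e inequality shows that the combined effect of all distant contacts is deterministic up to an error $o(1/z)$, in units where $h$ has variance one. This is smaller than the typical indentation $1/z$ of a summit. Minimality then traps the response to the planted summit between two single-summit solutions. Finally, convexity and Ehrhard's inequality show that rare depressions of $u$ contribute nothing in the limit.

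The results are as follows. Suppose that the covariance of $h$ is $o(1/\log|x|)$ at infinity and that $h$ has local Hurst exponent $H\in(0,1]$. Then $\bar p$ is asymptotic to a constant times $z^{1/H-1}\bp(h>z)$ (Theorem~\ref{thm:load}), and the stiffness is asymptotic to $\bar p\sqrt{2\log(1/\bar p)}$ (Corollary~\ref{cor:stiff}). For smooth surfaces, isotropic or not, we obtain the asymptotics of $A$, the limiting law of the pressure, and the limit $\kappa\to\sqrt{8\eK\eE/\pi}$ (Theorem~\ref{thm:area}). This limit is at least $\sqrt{2\pi}$, with equality for isotropic surfaces. Thus the constant of Bush, Gibson and Thomas is exact and Persson's is not. The load--gap law can fail if the covariance is only $O(1/\log|x|)$ (Proposition~\ref{prop:sharp}).

The closest earlier work is \cite{BGT}, together with its anisotropic variant \cite{BGK} and the analysis of such models in \cite{CB}. Those papers compute with noninteracting summits, and \cite{CGP} adds a mean-field correction. What is new here is the proof that the asymptotics hold for \eqref{eq:intro} itself, the extension to fractal surfaces, which have no Hertzian summits, and the sharp decay condition. Several of our tools are borrowed. Conditioning and rescaling at a high value is the method of Pickands \cite{Pickands,Piterbarg}, and the decay condition is Berman's \cite{Berman}. Bounding the variance of a Gaussian optimum by the overlap of its optimizer is standard \cite{Chatterjee}. The use of Ehrhard's inequality for lower tails of convex functions follows Paouris and Valettas \cite{PV}. Fractional obstacle problems with many small random obstacles of prescribed capacity were homogenized in \cite{CM}.

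Section~\ref{sec:prelim} collects facts on the Cauchy process, Gaussian measures and Hertz contact. Section~\ref{sec:contact} treats \eqref{eq:intro} for a deterministic surface. Section~\ref{sec:light} proves the light-load laws, and Section~\ref{sec:conclusion} discusses their scope.

\section{Preliminaries}\label{sec:prelim}
We choose the unit of pressure so that $E^*=2$. We write $B_r$ for the open disc of radius $r$ about the origin, and $\phi$, $\Phi$ and $\bar\Phi=1-\Phi$ for the standard normal density, distribution function and tail. Positive constants $c,C$ may change from line to line and never depend on the load.

\subsection{The Cauchy process}
Let $L=(-\Delta)^{1/2}$ on $\R^2$. Let $X$ be the Cauchy process, which has generator $-L$, and write $\mathrm E_x$ for expectation over $X$ started at $x$. Its semigroup $P_s$ has kernel
\[
\pi_s(y)=\frac{s}{2\pi(s^2+|y|^2)^{3/2}},\qquad |\nabla\log\pi_s|\leq\frac{3}{2s}.
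\]
Let $\cg$ be the space of continuous functions with $\|f\|_\cg:=\sup_x|f(x)|/\log(2+|x|)<\infty$. For $f\in\cg$ we read $Lf$ as a distribution. The value at a single point means $Lf(x)=\lim_{s\downarrow0}(f-P_sf)(x)/s$. We use the following standard facts.
\begin{enumerate}[label=(P\arabic*)]
\item For $f\in\cg$, $q\in\R$ and $D$ open, $Lf+q\geq0$ in $D$ if and only if $f(X_s)-qs$, stopped on leaving $D$, is a supermartingale for every starting point. In particular, if $D$ is bounded, $Lf\geq0$ in $D$ and $f\geq0$ off $D$, then $f\geq0$.
\item A disc of radius $r$ whose center is at distance $d$ from $X_0$ is hit with probability at most $r/d$.
\item If $f\in\cg$ and $Lf+q=0$ in $B_3$, then $\|f\|_{C^2(B_1)}\leq C|q|+C\int|f(y)|(1+|y|)^{-3}\,dy$.
\end{enumerate}
Fact (P1) follows from mollification and Dynkin's formula. Facts (P2) and (P3) follow from the explicit hitting and exit laws of discs \cite{BGR}, the latter averaged over radii in $(2,3)$.

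\subsection{Gaussian inequalities}
Let $h$ be a continuous centered Gaussian field, and let $F=F(h)$ be $1$-Lipschitz along the Cameron--Martin space. Then \cite[Chapters 4 and 5]{Bogachev}
\begin{equation}\label{eq:gauss}
\bp(|F-\E F|\geq r)\leq2e^{-r^2/2},\qquad \operatorname{Var}F\leq\E\|DF\|^2,
\end{equation}
where $DF$ is the Cameron--Martin gradient, which exists almost surely. If $h$ has unit variance at every point, the Cameron--Martin norm dominates the uniform norm.

We call a family of random variables \emph{uniformly sub-Gaussian} if $\bp(|V|\geq r)\leq Ce^{-cr^2}$ for every member $V$ and all $r\geq0$. This property is preserved by finite sums and by averages.

\begin{lemma}\label{lem:ehrhard}
If $F$ is a measurable convex function of $h$ and $\bp(|F-m|\leq b)\geq3/4$ with $b>0$, then $\bp(F\leq m-rb)\leq Ce^{-cr^2}$ for all $r\geq0$, with absolute constants.
\end{lemma}
\begin{proof}
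By Ehrhard's inequality \cite{Ehrhard}, $\Psi(a)=\Phi^{-1}(\bp(F\leq a))$ is concave. With $q=\Phi^{-1}(3/4)$ we have $\Psi(m+b)\geq q$ and $\Psi(m-2b)\leq-q$. Hence $\Psi(m-rb)\leq-q-\frac{2q}{3}(r-2)$ for $r\geq2$.
\end{proof}

\subsection{Hertz contact}\label{sec:hertz}
For a continuous $f$ whose positive part has compact support, put
\[
\red f(y)=\sup_\tau\mathrm E_y f^+(X_\tau),
\]
the supremum being over finite stopping times. This is the displacement of a half-space indented by the single punch $f$. The function $\red f$ is continuous and dominates $f^+$. Moreover, $L\red f$ is a nonnegative measure carried by the coincidence set $\{\red f=f\}$. The map $f^+\mapsto\red f$ is monotone and $1$-Lipschitz in the uniform norm. By (P2),
\begin{equation}\label{eq:decay}
\red f(y)\leq\min(1,K/|y|)\sup f^+\qquad\text{if }f\leq0\text{ off }B_K.
\end{equation}

Let $\Sigma=\operatorname{diag}(\lambda_1,\lambda_2)$ with $0<\lambda_1\leq\lambda_2$, and put $\sigma^2=\lambda_1+\lambda_2$. Let $\eK$ and $\eE$ be the complete elliptic integrals of the first and second kind, at the modulus $k\in[0,1)$ determined by
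\begin{equation}\label{eq:modulus}
\frac{\lambda_2}{\lambda_1}=\frac{(1-k^2)^{-1}\eE-\eK}{\eK-\eE},
\end{equation}
with $k=0$ if $\lambda_1=\lambda_2$. Define
\[
N(y)=\frac{\sigma^2\eK}{2\eE}\big((1-k^2)y_1^2+y_2^2\big),\qquad \beta=\sigma\sqrt{\frac{2}{\eK\eE}}.
\]
In this notation Hertz's solution \cite[Section 4.2]{Johnson} reads as follows.

\begin{lemma}[Hertz]\label{lem:hertz}
Let $q(y)=\delta-\frac\alpha2\langle y-y_0,\Sigma(y-y_0)\rangle$ with $\delta\in\R$, $\alpha>0$ and $y_0\in\R^2$. Then
\[
\{\red q=q\}=\{y:\alpha N(y-y_0)\leq\delta\},\qquad
L\red q(y)=\beta\sqrt{\alpha\,\big(\delta-\alpha N(y-y_0)\big)^+}.
\]
\end{lemma}

\section{The contact problem}\label{sec:contact}

\begin{definition}\label{def:contact}
Given $h\in\cg$ and $\bar p>0$, a function $u\in\cg$ solves the contact problem if
\begin{enumerate}[label=\arabic*.]
\item $u\geq h$,
\item $\mu:=Lu+\bar p$ is a nonnegative measure,
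\item $\mu$ is carried by the contact set $\cc:=\{u=h\}$.
\end{enumerate}
\end{definition}

The next proposition is the classical link between obstacle problems and optimal stopping, in the form we need.

\begin{proposition}\label{prop:contact}
The contact problem has a unique solution,
\begin{equation}\label{eq:stop}
u[h](x)=\sup_\tau\mathrm E_x\big[h(X_\tau)-\bar p\,\tau\big],
\end{equation}
where $\tau$ ranges over integrable stopping times. It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is the smallest element of $\cg$ satisfying Conditions~1 and~2.
\item For each $x$, the value $u[h](x)$ is convex and positively homogeneous in $(h,\bar p)$. Moreover $|u[h+f]-u[h]|\leq\sup|f|$.
\item The process $X$ hits $\cc$. If $\omega_x$ is the hitting distribution from $x$, then
\[
u[h+f](x)\geq u[h](x)+\int f\,d\omega_x,\qquad f\in\cg.
\]
\item $u[h](0)\leq C\|h\|_\cg\log(2+\|h\|_\cg/\bar p)$.
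\end{enumerate}
\end{proposition}
\begin{proof}
The function $V(x)=(1+|x|^2)^{1/4}$ has bounded $LV$, so $\mathrm E_0V(X_\tau)\leq1+C\,\mathrm E_0\tau$. By Jensen's inequality,
\begin{equation}\label{eq:log}
\mathrm E_x\log(2+|X_\tau|)\leq\log(2+|x|)+C\log(2+\mathrm E_x\tau).
\end{equation}
This gives (iv) and the logarithmic growth of the function $u$ in \eqref{eq:stop}. It also shows that, for $x$ in a bounded set, only stopping times with bounded mean matter. For these, the variables $\log(2+|X_\tau|)$ are uniformly integrable, and hence $u$ is continuous.

By optimal stopping theory \cite[Chapter I]{PS}, $u(X_s)-\bar ps$ is a supermartingale, and it is a martingale until $X$ enters $\{u=h\}$. By (P1), $u$ solves the contact problem. If $v\in\cg$ satisfies Conditions~1 and~2, then (P1) and optional stopping give $v\geq u$. This proves (i).

Now let $v$ be any solution and $\tau$ the entrance time of $\{v=h\}$. Then $v(x)=\mathrm E_x[v(X_{\tau\wedge n})-\bar p(\tau\wedge n)]$, and \eqref{eq:log} forces $\mathrm E_x\tau<\infty$. Letting $n\to\infty$ gives $v(x)=\mathrm E_x[h(X_\tau)-\bar p\tau]\leq u(x)$. Thus $v=u$ and $\tau$ is optimal. Using this $\tau$ for $h+f$ gives (iii). Property (ii) is clear from \eqref{eq:stop}.
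\end{proof}

The measure $\mu$ can be recovered from $u$. Put $k_s=s^{-1}\int_0^s\pi_r\,dr$, that is,
\[
k_s(y)=\frac1{2\pi s}\Big(\frac1{|y|}-\frac1{\sqrt{s^2+|y|^2}}\Big).
\]
Then
\begin{equation}\label{eq:ks}
k_s*\mu\leq\frac{u-P_su}{s}+\bar p\quad\text{everywhere, with equality almost everywhere.}
\end{equation}
Indeed, the two sides agree as distributions, the right side is continuous, and the left side is lower semicontinuous.

\begin{lemma}\label{lem:density}
If $h\in\cg\cap C^2$, then $p(x):=\bar p+Lu(x)$ exists at every $x\in\cc$. With $p:=0$ off $\cc$, we have $\mu=p\,dx$.
\end{lemma}
\begin{proof}
Let $g=u-h\geq0$. At $x\in\cc$ the right side of \eqref{eq:ks} equals
\[
\bar p+s^{-1}(h-P_sh)(x)-s^{-1}P_sg(x).
\]
The second term converges as $s\downarrow0$ and is locally uniformly bounded. The third term is nonpositive and monotone in $s$, and the sum is nonnegative. Hence $p(x)$ exists. Since $k_s\geq cs^{-2}$ on $B_s$, we also get $\mu(x+B_s)\leq Cs^2$ for $s\leq1$, locally uniformly in $x\in\cc$. As $\cc$ carries $\mu$, the measure $\mu$ has a locally bounded density. The functions $k_s*\mu$ converge to this density almost everywhere, and \eqref{eq:ks} identifies it with $p$.
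\end{proof}

\section{Light-load limits for Gaussian surfaces}\label{sec:light}

\subsection{Model and mean gap}

\begin{assumption}\label{asm}
The surface $h$ is a continuous centered stationary Gaussian field on $\R^2$ with covariance $\rho$, where $\rho(0)=1$ and
\begin{enumerate}[label=\roman*.]
\item $1-\rho(x)\sim\psi(x):=\frac12\langle x,\Sigma x\rangle^H$ as $x\to0$, for some $H\in(0,1]$ and some positive definite $\Sigma$,
\item $\rho(x)\log|x|\to0$ as $|x|\to\infty$.
\end{enumerate}
\end{assumption}

\begin{remark}
Unit variance is a normalization, by Proposition~\ref{prop:contact}(ii). The assumption covers the isotropic power-law spectra used in simulations, with a cutoff or a plateau at long wavelengths. With a cutoff at short wavelengths the surface is smooth and $H=1$. Without one, $H<1$ is the Hurst exponent.
\end{remark}

By \eqref{eq:gauss} and a union bound over unit discs, $\|h\|_\cg$ has all moments. The solution $u=u[h]$ is therefore a square-integrable stationary field. We define the \emph{mean gap} and the \emph{contact area} by
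\[
z=\E u(0)=\E(u-h)(0),\qquad A=\bp(0\in\cc).
\]
Since $h$ is mixing, both are also spatial averages. All limits below are taken as $\bar p\downarrow0$ with $\rho$ fixed. We write $\rho^*(r)=\sup_{|x|\geq r}|\rho(x)|$, so that $\rho^*(r)=o(1/\log r)$.

The first lemma shows that, seen from a typical point, the elastic surface is flat to within $o(1/z)$.

\begin{lemma}\label{lem:flat}
Under Assumption~\ref{asm} the following hold.
\begin{enumerate}[label=(\roman*)]
\item $z\to\infty$, and $z=O(\log(1/\bar p))$.
\item Fix $\theta\in(0,1/3]$ and let $R=\exp(\theta^2z^2/10)$. For small $\bar p$, the event
\[
G_\theta=\big\{u\geq(1-\theta)z\text{ and }|h|\leq\theta z\text{ on }B_R\big\}
\]
has probability at least $1-1/R$. On this event $\cc\cap B_R=\emptyset$.
\item $\operatorname{Var}u(0)=o(z^{-2})$.
\item $z\|u-z\|_{C^2(B_1)}\to0$ in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
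(i) The upper bound follows from Proposition~\ref{prop:contact}(iv). Fix $r$ and let $s=\bar p^{-1/2}\geq r$. By \eqref{eq:ks} and the bound on $\nabla\log\pi_s$, for $x\in B_r$,
\[
u(x)\geq P_su(x)-\bar ps\geq P_su(0)-Crs^{-1}P_s|u|(0)-\bar ps.
\]
Since $u\geq h$, we have $\E|u(0)|\leq z+1$. Taking expectations gives
\begin{equation}\label{eq:inf}
\E\inf_{B_r}u\geq z-o(1).
\end{equation}
Thus $\E[u(x)-\inf_{B_r}u]\to0$ for each $x\in B_r$. For any fixed points $x_1,\dots,x_n$ it follows that
\[
\E\max_ih(x_i)\leq\E\max_iu(x_i)\leq z+o(1).
\]
The left side can be made arbitrarily large because $\rho$ vanishes at infinity.

(ii) The functionals $\inf_{B_1}u$ and $\sup_{B_1}|h|$ are $1$-Lipschitz in the uniform norm. We cover $B_R$ by $CR^2$ unit discs and use \eqref{eq:gauss} and \eqref{eq:inf}. This gives $\bp(G_\theta^c)\leq CR^2e^{-\theta^2z^2/3}\leq1/R$ for large $z$.

(iii) By Proposition~\ref{prop:contact}(iii), the linear functional $f\mapsto\int f\,d\omega_0$ is a subgradient of $h\mapsto u[h](0)$. It therefore equals the gradient almost surely, and \eqref{eq:gauss} gives
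\[
\operatorname{Var}u(0)\leq\E\iint\rho(x-y)\,\omega_0(dx)\,\omega_0(dy).
\]
Take $\theta=1/3$. On $G_\theta$ the measure $\omega_0$ is carried by $\{|x|\geq R\}$. For such $x$, (P2) gives $\omega_0(x+B_{\sqrt R})\leq R^{-1/2}$. Hence
\[
\operatorname{Var}u(0)\leq R^{-1}+R^{-1/2}+\rho^*(\sqrt R).
\]
The right side is $o(z^{-2})$, since $\log R$ is a constant multiple of $z^2$.

(iv) On $G_{1/3}$ we have $L(u-z)+\bar p=0$ in $B_3$. By (P3) and stationarity,
\[
\E\big[\|u-z\|_{C^2(B_1)};G_{1/3}\big]\leq C\bar p+C\,\E|u(0)-z|,
\]
which is $o(1/z)$ by (i) and (iii).
\end{proof}

\subsection{Response to a single summit}
For $t\in\R$ put
\[
h^t=h+\big(z+t/z-h(0)\big)\rho .
\]
This field has the law of $h$ conditioned on $h(0)=z+t/z$. Hence, for every nonnegative measurable functional $J$,
\begin{equation}\label{eq:cond}
\E\big[J(h);h(0)\geq0\big]=\frac{\phi(z)}z\int_{-z^2}^\infty e^{-t-t^2/(2z^2)}\,\E J(h^t)\,dt.
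\end{equation}
Let $u^t$, $\mu^t$ and $\cc^t$ be the solution, the pressure measure and the contact set for $h^t$. With $\ell=z^{-1/H}$, we define
\[
f_t(y)=z\,(h^t-u)(\ell y),\qquad w_t(y)=z\,(u^t-u)(\ell y).
\]
Thus $w_t\geq f_t$, with equality exactly on $\cc^t/\ell$. Let $F_t$ equal $f_t$ on $B_{1/\ell}$ and $\min(f_t,-1)$ elsewhere. We have
\begin{equation}\label{eq:ft}
f_t(y)=t\rho(\ell y)-z^2\big(1-\rho(\ell y)\big)+W_z(y)-z\big(u(\ell y)-z\big),
\end{equation}
where $W_z(y)=z\,(h-h(0)\rho)(\ell y)$. The Gaussian field $W_z$ vanishes at the origin, and
\[
\E\big(W_z(y)-W_z(y')\big)^2=2z^2\big(1-\rho(\ell y-\ell y')\big)-z^2\big(\rho(\ell y)-\rho(\ell y')\big)^2.
\]
This is at most $C|y-y'|^{2H}$ and tends to $2\psi(y-y')$. Hence $W_z$ converges in law, locally uniformly, to the centered Gaussian field $W$ with $W(0)=0$ and $\E(W(y)-W(y'))^2=2\psi(y-y')$.

Dudley's bound gives $\E\sup_{B_r}|W_z|\leq Cr^H$. Summing over dyadic $r$, we obtain
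\begin{equation}\label{eq:growth}
\E\sup_y\frac{|W_z(y)|}{1+|y|^{3H/2}}\leq C,
\end{equation}
and the same bound holds for $W$. By \eqref{eq:ft} and Lemma~\ref{lem:flat}(iv), for fixed $t$ the field $F_t$ converges in law, locally uniformly, to
\[
Y_t:=t+W-\psi.
\]
The positive part of $Y_t$ has compact support almost surely.

\begin{proposition}\label{prop:local}
Fix $T\geq0$ and $\ep\in(0,1/2)$. There is $K<\infty$ such that, for all small $\bar p$, the following holds with probability at least $1-\ep$. The set $\cc$ does not meet $B_3$, and for every $t\in[-z^2,T]$,
\begin{enumerate}[label=(\alph*)]
\item $F_t$ is continuous, $F_t\leq K$ everywhere, and $F_t\leq-1$ off $B_K$,
\item $\red(F_t+\ep)-\ep\leq w_t\leq\red(F_t-\ep)+\ep$ on $\R^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\rho_1=\sup_{|x|\geq1}\rho(x)$. If $\rho(x)=1$ for some $x\neq0$, then $\rho$ would be periodic. Hence $\rho<1$ off the origin and $\rho_1\in[0,1)$. We work on $G_\theta$ with $\theta=(1-\rho_1)/4$, and write $a=z+t/z\in[0,z+T/z]$.

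\emph{Step 1: The planted summit is isolated.} On $B_R$ we have $h^t\leq a\rho+2\theta z$ and $u\geq(1-\theta)z$. At every point of $B_R$ where $\rho\leq\rho_1$, it follows that
\[
h^t-u\leq-\theta z+T/z,
\]
and so $f_t\leq-1$ at the corresponding rescaled point. This covers $B_R\setminus B_1$ and the points of $B_1$ where $\rho<0$. In particular $F_t=f_t$ on $B_{R/\ell}$, and $F_t$ is continuous.

At the remaining points of $B_1$ we use \eqref{eq:ft} and $1-\rho(x)\geq c|x|^{2H}$ to get
\[
f_t(y)\leq T-c|y|^{2H}+|W_z(y)|+z\sup_{B_1}|u-z|.
\]
By \eqref{eq:growth} and Lemma~\ref{lem:flat}, we can choose $K$ so that $G_\theta$ and (a) both hold with probability at least $1-\ep$.

\emph{Step 2: The change at distant points.} Since $|a-h(0)|\leq2z$, Assumption~\ref{asm}(ii) gives, for small $\bar p$,
\begin{equation}\label{eq:far}
z\,|h^t-h|\leq2z^2\rho^*(R)\leq\ep/2\qquad\text{off }B_R.
\end{equation}

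\emph{Step 3: Upper bound.} Let $v=\red(F_t-\ep)+\ep$, so that $v\geq\max(F_t,\ep)$ and $Lv\geq0$. On $B_{R/\ell}$ we have $f_t=F_t$. Elsewhere $f_t\leq\ep/2$, by \eqref{eq:far} and $h\leq u$. Hence $u+z^{-1}v(\cdot/\ell)$ satisfies Conditions~1 and~2 for $h^t$. By Proposition~\ref{prop:contact}(i), $w_t\leq v$.

\emph{Step 4: Lower bound.} The set $\cc$ lies outside $B_R$. Proposition~\ref{prop:contact}(iii) and \eqref{eq:far} therefore give $w_t\geq-\ep/2$ everywhere. For the same reason $Lu+\bar p=0$ in $B_R$, so $Lw_t\geq0$ in $B_{R/\ell}$.

Now let $v=\red(F_t+\ep)-\ep$. On the set $\{v=F_t\}$ we have $v\leq f_t\leq w_t$. Off $B_{R/\ell}$, the bound \eqref{eq:decay} gives
\[
v\leq K(K+1)\ell/R-\ep\leq-\ep/2\leq w_t.
\]
The remaining points form a bounded open set in which $Lv=0$. By (P1), $w_t\geq v$ there as well.
\end{proof}

Proposition~\ref{prop:local} describes typical realizations. The weight $e^{-t}$ in \eqref{eq:cond} is large for negative $t$, so we must also control the rare event that the elastic surface is low.

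\begin{lemma}\label{lem:tail}
The variables $z\,(z-u(x))^+$ and $z\,(z-u^t(x))^+$, for $x\in\R^2$, $t\in[-z^2,0]$ and small $\bar p$, are uniformly sub-Gaussian.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flat}(iii) and stationarity, $\bp(|u(x)-z|\leq1/z)\geq7/8$. By Proposition~\ref{prop:local} with $T=0$ and $\ep=1/8$, we have $\sup|w_t|\leq K+1$ with probability at least $7/8$. Hence $\bp(|u^t(x)-z|\leq(K+2)/z)\geq3/4$. Since $h^t$ is an affine function of $h$, both $u(x)$ and $u^t(x)$ are convex in $h$. Lemma~\ref{lem:ehrhard} applies.
\end{proof}

\subsection{Load and stiffness}

\begin{theorem}\label{thm:load}
Suppose that Assumption~\ref{asm} holds. Then, as $\bar p\downarrow0$,
\begin{equation}\label{eq:load}
\bar p\sim\ch\,z^{1/H-1}\,\bar\Phi(z).
\end{equation}
The constant $\ch\in(0,\infty)$ depends only on $H$ and $\Sigma$. For any nonnegative $\eta\in C_c^\infty(\R^2)$ with integral one,
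\begin{equation}\label{eq:const}
\ch=\int_\R e^{-t}\,\E\Big[\int\eta\,d(L\red Y_t)\Big]\,dt.
\end{equation}
\end{theorem}
\begin{proof}
Fix $\eta$, supported in $B_b$. Put
\[
M=\frac z\ell\int\eta(x/\ell)\,\mu(dx),
\]
and define $M_t$ in the same way from $\mu^t$. Stationarity of $u$ gives $\E\mu=\bar p\,dx$, and hence $\E M=z\ell\bar p$. We evaluate $\E M$ by \eqref{eq:cond}.

\emph{Step 1: Convergence for fixed $t$.} On the event of Proposition~\ref{prop:local} we have $\mu^t=L(u^t-u)$ in $B_3$. Rescaling gives $M_t=\int w_t\,L\eta\,dy$. Part (b) of the proposition gives $\sup|w_t-\red F_t|\leq\ep$. Part (a) and the local convergence of $F_t$ show that $F_t^+$ converges in law to $Y_t^+$ in the uniform norm. Since $L\eta$ is integrable and $\ep$ is arbitrary,
\[
M_t\longrightarrow\int\red Y_t\,L\eta\,dy=\int\eta\,d(L\red Y_t)\qquad\text{in law.}
\]

\emph{Step 2: A pathwise bound.} If $M>0$, there is a point $x\in\cc\cap B_{b\ell}$. Since $k_1\geq c/\ell$ on $B_{2b\ell}$, the inequality \eqref{eq:ks} gives
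\[
c\,\ell^{-1}\mu(B_{b\ell})\leq h(x)-P_1u(x)+\bar p.
\]
Moreover $P_1u(x)\geq z-CP_1(z-u)^+(0)$. Therefore
\begin{equation}\label{eq:dom}
M\leq C(S+D)^+,\qquad S=z\Big(\sup_{B_{b\ell}}h-z\Big),\qquad D=Cz\,P_1(z-u)^+(0)+z\bar p.
\end{equation}
The same bound holds for $M_t$, with $S_t$ and $D_t$ defined from $h^t$ and $u^t$.

\emph{Step 3: Domination.} Let $t\in[-z^2,0]$. For small $\bar p$ we have $\rho\geq1/2$ on $B_{b\ell}$, so $S_t\leq t/2+\sup_{B_b}|W_z|$. The last supremum is uniformly sub-Gaussian by \eqref{eq:gauss}, and so is $D_t$ by Lemma~\ref{lem:tail}. Hence $\E M_t^2\leq Ce^{-ct^2}$.

For $t>0$ we have $S_t\leq t+\sup_{B_b}|W_z|$ and $u^t\geq u^0-t/z$. Hence $D_t\leq D_0+Ct$ and $\E M_t^2\leq C(1+t^2)$.

Finally, on $\{h(0)<0\}$ we have $S\leq-z^2+z\sup_{B_{b\ell}}|h-h(0)|$. The second term and $D$ are uniformly sub-Gaussian. Thus $\E[M;h(0)<0]\leq Ce^{-cz^4}$, which is $o(\bar\Phi(z))$.

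\emph{Step 4: Conclusion.} By Steps~1 and~3, $\E M_t$ converges for every $t$, and dominated convergence applies in \eqref{eq:cond}. Since $\phi(z)/z\sim\bar\Phi(z)$, the ratio $z\ell\bar p/\bar\Phi(z)$ tends to the right side of \eqref{eq:const}, which is finite.

The ratio does not involve $\eta$, so its limit is the same for all $\eta$. If the limit were zero, then $L\red Y_t$ would vanish almost surely for almost every $t$. By (P1) and \eqref{eq:decay}, $\red Y_t$ would vanish too. This is impossible for $t>0$, because $\red Y_t(0)\geq t$.
\end{proof}

By Proposition~\ref{prop:contact}(ii), $z$ is a convex function of $\bar p$. The \emph{stiffness} of the interface is $-1/z'(\bar p)$, where $z'$ denotes either one-sided derivative.

\begin{corollary}\label{cor:stiff}
Under Assumption~\ref{asm}, $z\sim\sqrt{2\log(1/\bar p)}$ and
\[
-1/z'(\bar p)\sim\bar p\sqrt{2\log(1/\bar p)}.
\]
\end{corollary}
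\begin{proof}
Taking logarithms in \eqref{eq:load} gives the first claim. It also gives $z(\lambda\bar p)^2-z(\bar p)^2\to-2\log\lambda$ for fixed $\lambda>0$, and hence $z(\bar p)\,(z(\lambda\bar p)-z(\bar p))\to-\log\lambda$. For $\lambda>1$, convexity gives
\[
\frac{z(\bar p)-z(\bar p/\lambda)}{1-1/\lambda}\leq\bar p\,z'(\bar p)\leq\frac{z(\lambda\bar p)-z(\bar p)}{\lambda-1}.
\]
We multiply by $z(\bar p)$, let $\bar p\downarrow0$, and then let $\lambda\downarrow1$. This shows that $\bar p\,z\,z'\to-1$.
\end{proof}

\subsection{Contact area and pressure}
Suppose now that $h$ has $C^2$ paths. Then $H=1$, the matrix $\Sigma$ is the covariance of $\nabla h(0)$, and $\sigma^2=\operatorname{tr}\Sigma$ is the mean square slope. We choose coordinates in which $\Sigma$ is as in Section~\ref{sec:hertz}, and put
\[
\gamma=\frac{\sqrt{\det\Sigma}}{2\pi}\int e^{-N(y)}\,dy
=\frac{\sqrt{\lambda_1\lambda_2}}{\lambda_1+\lambda_2}\cdot\frac{\eE}{\eK\sqrt{1-k^2}}.
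\]

\begin{theorem}\label{thm:area}
Suppose that Assumption~\ref{asm} holds and that $h$ has $C^2$ paths. Then, as $\bar p\downarrow0$,
\[
A\sim\gamma\,\bar\Phi(z),\qquad \bar p\sim\frac{\sqrt\pi}2\,\beta\gamma\,\bar\Phi(z),
\]
and $\bp\big(p(0)>s\mid0\in\cc\big)\to e^{-s^2/\beta^2}$ for every $s\geq0$. Consequently
\begin{equation}\label{eq:kappa}
\kappa=\frac{E^*\sigma A}{\bar p}\longrightarrow\sqrt{\frac{8\,\eK\eE}{\pi}}.
\end{equation}
If $\lambda_1=\lambda_2$, in particular if $h$ is isotropic, then $\gamma=1/2$ and $\kappa\to\sqrt{2\pi}$.
\end{theorem}
\begin{proof}
\emph{Step 1: The limiting summit.} Here $\ell=1/z$. Let $\zeta=\nabla h(0)$. By \eqref{eq:ft} and Lemma~\ref{lem:flat}(iv), for fixed $t$ the function $F_t$ converges in probability, in $C^2$ on every disc, to
\[
Y_t(y)=t+\langle\zeta,y\rangle-\tfrac12\langle y,\Sigma y\rangle=\delta-\tfrac12\langle y-y_0,\Sigma(y-y_0)\rangle,
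\]
where $y_0=\Sigma^{-1}\zeta$ and $\delta=t+\frac12\langle\zeta,\Sigma^{-1}\zeta\rangle$. Under the change of variables $(t,\zeta)\mapsto(\delta,y_0)$,
\begin{equation}\label{eq:change}
e^{-t}\,dt\,\bp(d\zeta)=\frac{\sqrt{\det\Sigma}}{2\pi}\,e^{-\delta}\,d\delta\,dy_0.
\end{equation}
For any fixed $y$, the image of this measure under $\delta-N(y-y_0)$ is $\gamma e^{-r}\,dr$ on $\R$. Lemma~\ref{lem:hertz} and \eqref{eq:const} therefore give
\[
\ch=\gamma\int_0^\infty\beta\sqrt r\,e^{-r}\,dr=\frac{\sqrt\pi}2\,\beta\gamma.
\]
With Theorem~\ref{thm:load}, this proves the formula for $\bar p$.

\emph{Step 2: Contact and pressure at the origin.} Let $r_t=\delta-N(y_0)$, and fix $t$ with $\bp(r_t=0)=0$. This holds for almost every $t$. Writing $p^t$ for the pressure of $h^t$, we claim that
\begin{equation}\label{eq:point}
\mathbf 1\{0\in\cc^t\}\to\mathbf 1\{r_t>0\},\qquad p^t(0)\to\beta\sqrt{r_t^+}\qquad\text{in probability.}
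\end{equation}
Fix $\ep\in(0,1/2)$ and consider the paraboloids
\[
q^\pm(y)=F_t(0)+\langle\nabla F_t(0),y\rangle-\tfrac{1\mp\ep}2\langle y,\Sigma y\rangle.
\]
By the $C^2$ convergence, $q^-\leq F_t\leq q^+$ on any fixed disc with probability tending to one. We take the disc so large that, with probability at least $1-2\ep$, the event of Proposition~\ref{prop:local} occurs and both $F_t$ and $q^-$ are at most $-1$ outside the disc. By part (b) of that proposition and the monotonicity of $\red$,
\[
v^-:=\red(q^-+\ep)-\ep\ \leq\ w_t\ \leq\ \red(q^+-\ep)+\ep=:v^+
\]
with probability at least $1-3\ep$ for small $\bar p$.

Fix $m\geq1$ and restrict to $\{|\zeta|\leq m,\ |r_t|\geq1/m\}$. As $\bar p\downarrow0$ and then $\ep\downarrow0$, the coefficients of $q^\pm\mp\ep$ tend to those of $Y_t$. Lemma~\ref{lem:hertz} then leaves two cases.

If $r_t<0$, the origin is outside the coincidence set of $q^-+\ep$. Hence $w_t(0)\geq v^-(0)>q^-(0)=f_t(0)$, and $0\notin\cc^t$.

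If $r_t>0$, the origin is interior to both coincidence sets. Hence $v^-(0)=w_t(0)=v^+(0)=f_t(0)$, and $0\in\cc^t$. The three functions are ordered and agree at the origin, so
\[
Lv^+(0)\leq Lw_t(0)\leq Lv^-(0).
\]
The middle term equals $p^t(0)$, because $z\ell=1$ and $Lu+\bar p=0$ in $B_3$. The outer terms tend to $\beta\sqrt{r_t}$ by Lemma~\ref{lem:hertz}. Letting $m\to\infty$ proves \eqref{eq:point}.

\emph{Step 3: Integration.} If $0\in\cc^t$, then $u^t(0)=z+t/z$. Lemma~\ref{lem:tail} gives $\bp(0\in\cc^t)\leq Ce^{-ct^2}$ for $t\in[-z^2,0]$. It also gives
\[
\bp\big(0\in\cc,\ h(0)<0\big)\leq\bp\big(u(0)<0\big)\leq Ce^{-cz^4}.
\]
Let $g\geq0$ be bounded and continuous. By \eqref{eq:cond}, \eqref{eq:point}, dominated convergence and \eqref{eq:change},
\[
\frac{\E\big[g(p(0));\,0\in\cc\big]}{\bar\Phi(z)}\longrightarrow\gamma\int_0^\infty g(\beta\sqrt r)\,e^{-r}\,dr.
\]
This proves the statements on $A$ and on the pressure. Since $E^*=2$, we obtain $\kappa\to4\sigma/(\sqrt\pi\beta)$, which is \eqref{eq:kappa}. If $\lambda_1=\lambda_2$, then $k=0$ and $\eK=\eE=\pi/2$.
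\end{proof}

\begin{remark}
The Cauchy--Schwarz inequality gives $\eK\eE\geq\pi^2/4$, with equality only for $k=0$. Moreover $\eK\eE\to\infty$ as $\lambda_2/\lambda_1\to\infty$. The possible limits of $\kappa$ thus fill the interval $[\sqrt{2\pi},\infty)$. Persson's theory predicts the limiting pressure tail $\exp(-s^2/2\sigma^2)$. The true tail $\exp(-\eK\eE s^2/2\sigma^2)$ has the same shape, with a scale smaller by the factor $\sqrt{\eK\eE}$.
\end{remark}

\subsection{Sharpness of the decay condition}
The elastic body follows sufficiently long waves without opening a gap. The next result shows that such waves can carry enough variance to change \eqref{eq:load} once Assumption~\ref{asm}(ii) is relaxed.

\begin{proposition}\label{prop:sharp}
There is a smooth isotropic Gaussian surface satisfying Assumption~\ref{asm}(i), with $\rho(x)=O(1/\log|x|)$, for which \eqref{eq:load} fails.
\end{proposition}
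\begin{proof}
We drop the normalization of the variance and write $Z[f;q]$ for the mean gap of a surface $f$ at load $q$. By \eqref{eq:stop}, $Z$ is subadditive in $(f,q)$, and
\[
Z[bf(\cdot/\Lambda);q]=b\,Z[f;q\Lambda/b],\qquad b,\Lambda>0.
\]
Also $Z[f;q]\to0$ as $q\to\infty$. Indeed, by \eqref{eq:log} the mean of the optimal stopping time tends to zero, so the solution decreases to $f$.

Let $\Theta(r)=\bar\Phi^{-1}(\sqrt{2\pi}\,r)$. For a smooth isotropic surface with variance $v$ and mean square slope $\sigma^2$, the relation \eqref{eq:load} is equivalent to
\begin{equation}\label{eq:inverse}
Z[f;q]=\sqrt v\,\Theta(q/\sigma)+o\big(1/\Theta(q/\sigma)\big),\qquad q\downarrow0.
\end{equation}
Multiplying the argument of $\Theta$ by $1+o(1)$ changes $\Theta$ by $o(1/\Theta)$.

Let $h_0,h_1,\dots$ be independent copies of a smooth isotropic field whose covariance is supported in $B_1$. For scales $\Lambda_n$ to be chosen, put $a_n=1/\log\Lambda_n$ and $p_n=\Lambda_n^{-1/2}$, and let
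\[
h=h_0+\sum_{n\geq1}\sqrt{a_n}\,h_n(\cdot/\Lambda_n).
\]
Let $h^{<n}$ be the sum of the terms of index less than $n$, with variance $v_n$ and mean square slope $\sigma_n^2$. Theorem~\ref{thm:area} applies to $h^{<n}$, and $\Theta(p_n/\sigma_n)\sim a_n^{-1/2}$ as $\Lambda_n\to\infty$. We can therefore choose $\Lambda_n$ inductively so that $a_n\leq a_{n-1}/4$, with $a_0=1$, and
\[
Z[h^{<n};p_n]\leq\sqrt{v_n}\,\Theta(p_n/\sigma_n)+\sqrt{a_n}/n.
\]
The field $h$ is then smooth and isotropic, with variance $v=\lim v_n$ and slope $\sigma=\lim\sigma_n$. Taking $h_0$ of unit variance, the covariance of $h$ at distance $r>1$ is at most $\sum_{\Lambda_n>r}a_n\leq2/\log r$ in absolute value.

Assign the load $q_m=\Lambda_m^{-3/4}$ to the term of index $m\geq n$. By scaling, its mean gap is $o(\sqrt{a_m})$. Let $p_n'=p_n+\sum_{m\geq n}q_m$, so that $p_n'\sim p_n$. Subadditivity gives
\[
Z[h;p_n']\leq\sqrt{v_n}\,\Theta(p_n'/\sigma)+o(\sqrt{a_n}).
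\]
Since $v-v_n\geq a_n$, we have
\[
(\sqrt v-\sqrt{v_n})\,\Theta(p_n'/\sigma)\geq(1+o(1))\frac{\sqrt{a_n}}{2\sqrt v}.
\]
Hence \eqref{eq:inverse} fails for $h$ along the loads $p_n'$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
For a fixed Gaussian surface under vanishing load, the long-range elastic interaction only sets the mean gap, and each summit responds as if it were alone (Proposition~\ref{prop:local}). This determines the relation between load and gap, and the stiffness, for smooth and fractal surfaces (Theorem~\ref{thm:load} and Corollary~\ref{cor:stiff}). For smooth surfaces it also determines the contact area and the pressure distribution (Theorem~\ref{thm:area}). In the isotropic case the area--load coefficient tends to $\sqrt{2\pi}$. Persson's value $\sqrt{8/\pi}$, the exponential gap law and the proportionality of stiffness to load all fail in this limit.

The limits are not claimed to be uniform in the spectrum, and the gap $z$ that governs them grows only like $\sqrt{2\log(1/\bar p)}$. The results therefore do not conflict with the smaller values of $\kappa$ found in simulations of broad spectra at contact areas of a few percent. They also do not determine the coefficient in the opposite order of limits, where the bandwidth tends to infinity before $\bar p/(E^*\sigma)$ tends to zero.

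\end{document}
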